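# The group of symplectic homeomorphisms of a high-dimensional ball is simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $n$, the group of compactly supported symplectic homeomorphisms of the $2n$-ball is simple. This is the opposite of what happens in dimension two. In these dimensions every such homeomorphism is a Hamiltonian homeomorphism in the sense of Oh and Müller, the Calabi homomorphism does not extend to Hamiltonian homeomorphisms, and Müller's question on the extended Hofer norm has a negative answer. The main tool is a squeezing theorem for compact sets with connected complement.

## 1. Introduction

For an open set $U\subset\mathbb R^{2n}$, let $\mathrm{Ham}(U)\subset\mathrm{Symp}(U)$ be the groups of compactly supported Hamiltonian and symplectic diffeomorphisms. Following Oh and Müller [OM], let $\mathrm{Sympeo}(U)$ be the group of homeomorphisms that are uniform limits of elements of $\mathrm{Symp}(U)$ supported in a common compact subset of $U$. Let $\mathrm{Hameo}(U)$ consist of the time-one maps of isotopies $\lim_i\phi^t_{H_i}$, where both the flows and the Hamiltonians converge uniformly, with a common compact support. It is a normal subgroup of $\mathrm{Sympeo}(U)$ containing $\mathrm{Ham}(U)$ ([OM], [Oh, §2]).

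Oh's paper [Oh] is directed at the question whether such homeomorphism groups are simple. It records three related problems:

- the conjecture that $\mathrm{Hameo}$ is in general a proper subgroup of the identity component of $\mathrm{Sympeo}$ (§3);
- Müller's question whether the Hofer norm of $\mathrm{Hameo}$ restricts to the usual one on $\mathrm{Ham}$ (§4);
- Fathi's conjecture that the Calabi homomorphism of the disc extends to $\mathrm{Hameo}$, which would exclude an infinite twist from $\mathrm{Hameo}$ (§§6–7).

**Previous results.** Fathi [F] proved that the compactly supported volume-preserving homeomorphisms of a ball of dimension at least three form a simple group. In dimension two, Cristofaro-Gardiner, Humilière and Seyfaddini [CHS] proved that this group is not simple and that $\mathrm{Hameo}$ is proper. With Mak and Smith they treated all compact oriented surfaces and extended the Calabi homomorphism [CHMSS].

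For balls of dimension $2n\ge4$ these questions have, to my knowledge, remained open. Mak, Seyfaddini and Smith [MSS] develop spectral invariants aimed at generalizing the two-dimensional results. Kawasaki [Kaw] showed that a positive answer to Müller's question would imply non-simplicity.

**New results.** There is an absolute constant $n_0$ such that the following statements hold for every $n\ge n_0$.

**Theorem A.**

1. If $U\subset \mathbb R^{2n}$ is an open ball, ellipsoid or polydisc, or $U=\mathbb R^{2n}$, then $\mathrm{Sympeo}(U)$ is simple.
2. There is $N=N(n)$ such that, for the unit ball $B$, every element of $\mathrm{Sympeo}(B)$ is a product of $N$ commutators in $\mathrm{Sympeo}(NB)$.

**Corollary B.**

1. For these $U$ we have $\mathrm{Hameo}(U)=\mathrm{Sympeo}(U)$. In particular, every infinite twist of the ball lies in $\mathrm{Hameo}$.
2. The Calabi homomorphism does not extend to a homomorphism $\mathrm{Hameo}(U)\to\mathbb R$.
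3. On $\mathrm{Ham}(\mathbb{CP}^n)$ the norms $\|\cdot\|_{\mathrm{Ham}}$ and $\|\cdot\|_{\mathrm{Hameo}}$ are not equivalent, and the Hofer norm is not $C^0$ lower semicontinuous.

Write $D(a)$ for the open disc of area $a$ centred at $0$.

**Theorem C.** There is $R=R(n)$ with the following property. Every compact set $X\subset D(1)\times\mathbb R^{2n-2}$ with volume at most $1$ and connected complement is mapped into the ball of radius $R$ by an element of $\mathrm{Ham}(\mathbb R^{2n})$.

For polydiscs, Theorem C is due to Guth [G]. Applied to a union of translates, it shows that one fixed ball contains arbitrarily many disjoint Hamiltonian images of a monotone product torus. Infinite packings were known for certain non-monotone tori [Ch], and finiteness was known for certain displaceable tori in $S^2\times S^2$ [PS]; see [BCC].

The constant $n_0$ depends on the commutator length of one explicit map of the disc, and I have not computed it. The dimensions $4\le 2n<2n_0$ are not settled here, nor is simplicity for closed manifolds.

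**The idea.** We find a radial function $r$ on $\mathbb C$, with integral zero, such that in a one-sided Hofer sense each commutator costs a bounded multiple of $r(z_0)$. The time-one map of $r$ is a product of some number $\ell$ of commutators. The time-one map of $r(z_1)+\dots+r(z_m)$ is then also a product of $\ell$ commutators, for every $m$. So $m$ copies of $r$ cost at most $L$ copies, with $L$ independent of $m$. When $m>L$, it follows that all positive multiples of $r$ have bounded cost, and hence so do all products of commutators (§2).

This gives Theorem C (§3). We then halve the support of any symplectic homeomorphism using boundedly many commutators (§§4–5), and finish with Fathi's infinite product.

### Conventions and quoted results

We put $[a,b]=aba^{-1}b^{-1}$ and $|\psi|=\sup_x|\psi(x)-x|$. A *box* is a bounded product of open intervals. We use $\iota_{X_H}\omega=-dH$. The path $\phi_H^t\phi_K^t$ has Hamiltonian $H_t+K_t\circ(\phi_H^t)^{-1}$, and $(\phi_K^t)^{-1}\phi_H^t$ has Hamiltonian $(H_t-K_t)\circ\phi_K^t$. On $\mathbb C$, the flow of $\rho=\pi|z|^2$ has period $1$. If $a$ and $b$ are supported in a set displaced by $e$, then
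$$[a,b]=[[a,e],b].\tag{1}$$

Besides Moser's method and cutting off Hamiltonians, the proofs of Theorems A and C use four known results.

**(T1)** (Banyaga [B].) Let $U\subset\mathbb R^{2n}$ be open and connected. The time-one map of a Hamiltonian compactly supported in $U$, with $\int_0^1\!\int_U H=0$, is a product of commutators in $\mathrm{Ham}(U)$. For any open cover $\{U_i\}$ of $U$, the groups $\mathrm{Ham}(U_i)$ generate $\mathrm{Ham}(U)$.

**(T2)** (Smale [Sm], with Moser's method.) For an open disc $D$, the group $\mathrm{Ham}(D)=\mathrm{Symp}(D)$ is contractible.

**(T3)** (Guth [G].) There is $C(n)$ with the following property. If $a_1\le\dots\le a_n$ and $b_1\le\dots\le b_n$ satisfy $C(n)a_1\le b_1$ and $C(n)\prod a_i\le\prod b_i$, then $\prod D(a_i)$ embeds symplectically in $\prod D(b_i)$.

**(T4)** (Alexander trick; see [Sch].) A symplectic embedding into $\mathbb R^{2n}$ of a neighbourhood of a compact convex set agrees on that set with an element of $\mathrm{Ham}(\mathbb R^{2n})$. If $U$ is star-shaped about $0$ and $w\in\mathrm{Symp}(U)$, then for $0<t\le1$ the maps $w$ and $x\mapsto tw(x/t)$ differ by an element of $\mathrm{Ham}(U)$.

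## 2. A uniform one-sided Hofer bound

Put $m=n-4$ and $W=\mathbb C^{n-1}$, with coordinates $z_0,\dots,z_{m+2}$ and actions $\rho_j=\pi|z_j|^2$. Fix an open ball $\Omega_0\subset W$, centred at $0$, containing the closure of $D(13)^{n-1}$. Fix an open cube $\Omega\supset\Omega_0$ such that some element of $\mathrm{Ham}(\Omega)$ displaces $\Omega_0$. The letter $C$ denotes constants depending only on $n$.

Fix a smooth nondecreasing $\lambda:\mathbb R\to[0,1]$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Put $\Lambda(u)=\sum_{j\ge0}\lambda(u-j)$, so that $|\Lambda(u)-u|\le1$ for $u\ge0$.

### 2.1. Families

A *family* is a smooth path $g=(g_t)_{t\in[0,1]}$ in $\mathrm{Ham}(\Omega)$ with $g_0=\mathrm{id}$. Families form a group under pointwise composition. For autonomous $F$, write $\langle F\rangle=(\phi_F^t)_t$. Then $\langle F+G\rangle=\langle F\rangle\langle G\rangle$ whenever $F$ and $G$ Poisson commute, for instance when both are functions of the actions.

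A *generator* of $g$ is a smooth function $H_{t,s}(z)$, compactly supported in $[0,1]^2\times\Omega$, such that $H_{0,s}=0$ and, for each $t$, the Hamiltonian $(H_{t,s})_{s\in[0,1]}$ has time-one map $g_t$. Define
$$\nu(g)=\inf\{\max H: H\text{ is a generator of }g\}\ge0 .$$
This is a parametrized one-sided Hofer norm, related to the partial orders of [ElP]. Write $g\lesssim h$ if $\nu(gh^{-1})\le C$, and $g\approx h$ if also $h\lesssim g$.

**Lemma 2.1.**

(a) We have $\nu(gh)\le\nu(g)+\nu(h)$, and $\nu(fgf^{-1})=\nu(g)$ for every smooth path $f$ in $\mathrm{Ham}(\Omega)$. Hence a bounded number of relations $\lesssim$ may be chained or multiplied.

(b) If the paths $g,h$ have Hamiltonians $G_t,H_t$, then $\nu(gh^{-1})\le\max(G-H)$.

(c) If $g$ is a family in $\mathrm{Ham}(\Omega_0)$ and $f\in\mathrm{Ham}(\Omega_0)$, then $fgf^{-1}\approx g$.

*Proof.* Part (a) follows from the formulas for Hamiltonians of products and conjugates. For (b), the path $h^{-1}g$ has Hamiltonian $K_t=(G_t-H_t)\circ h_t$, hence generator $tK_{ts}$.

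For (c), fix a Hamiltonian isotopy $e_s$ of $\Omega$ such that $e_1$ displaces $\Omega_0$. The Hamiltonian of $s\mapsto[g_t,e_s]$ vanishes at $t=0$ and is bounded in absolute value by $C$. So $c=[g,e_1]$ satisfies $\nu(c^{\pm1})\le C$. By (1), $[g,f]=c\cdot fc^{-1}f^{-1}$. Now apply (a). ∎

### 2.2. Suspending planar paths

Let $\mathcal P$ be the group of smooth paths $(g_u)_{u\ge0}$ in $\mathrm{Ham}(D(10))$ with $g_0=\mathrm{id}$. Their generators $H_{u,s}$ are defined as above.

Let $I\subset\{0,\dots,m\}$. For a planar map $g$, let $g^I$ act by $g$ on each $z_i$ with $i\in I$. For a planar function $G$, put $G^I=\sum_{i\in I}G(z_i)$.

An *$I$-weight* is a smooth function $\alpha\ge0$ of the actions, compactly supported in $D(11)^{n-1}$, such that $\partial\alpha/\partial\rho_i=0$ on $\{\rho_i\le10\}$ for each $i\in I$. It Poisson commutes with $G^I$ for every $G$ supported in $D(10)$.

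For $g\in\mathcal P$ with Hamiltonian $G_u$, define
$$S^I_\alpha(g)_t(z)=\phi_{t\alpha}^{\tau}(g_u^Iz),\qquad\text{where } u=t\alpha(z),\quad \tau=G^I_u(g^I_uz).$$
In particular, $S^I_\alpha(g)_t(z)=g^I_u(z)$ whenever $G_u=0$.

**Lemma 2.2.** The map $S_\alpha^I$ is a homomorphism from $\mathcal P$ to the families in $\mathrm{Ham}(\Omega_0)$. If $H$ is a generator of $g$, then $H^I_{t\alpha(z),s}(z)$ is a generator of $S^I_\alpha(g)$.

Consequently $S^I_\alpha$ sends an autonomous path $(\phi^u_G)_u$ to $\langle\alpha G^I\rangle$. It sends a path with a generator satisfying $|H|\le C$ to a family $\approx1$, uniformly in $\alpha$.

*Proof.* Let $\phi_{u,s}$ be the flow in $s$ of $H_{u,s}$. The vector field of $H^I_{t\alpha(z),s}(z)$ is $X_{H^I_{u,s}}+(\partial_uH^I_{u,s})X_{t\alpha}$, evaluated at $u=t\alpha(z)$. Since $\alpha$ commutes with all the functions $H^I_{u,s}$, its time-one map is
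$$z\mapsto\phi^\tau_{t\alpha}(g^I_uz),\qquad \tau=\int_0^1(\partial_uH^I_{u,s})(\phi^I_{u,s}z)\,ds .$$
Let $G_{u,s}$ be the Hamiltonian of $u\mapsto\phi_{u,s}$. The standard variation formula
$$\partial_s(G_{u,s}\circ\phi_{u,s})=(\partial_uH_{u,s})\circ\phi_{u,s}$$
gives $\tau=G^I_u(g^I_uz)$. This proves the statement about generators.

If $h\in\mathcal P$ has Hamiltonian $K_u$, the time $\tau$ attached to $gh$ is $G^I_u(g^I_uh^I_uz)+K^I_u(h^I_uz)$. This proves the homomorphism property. ∎

### 2.3. The cost of a commutator

Fix a smooth nonincreasing function $f$ on $[0,\infty)$ with $f'=-1$ on $[0,3]$ and $f=0$ on $[4,\infty)$. Define a function on $\mathbb C$ by
$$r=\tfrac12f(\rho)-f(2\rho).$$
It is smooth, is supported in $D(10)$, and has integral zero.

The next lemma is an algebraic version of the crossing of strips in [G], carried out with no loss of volume. It uses a planar map in the style of Traynor [T].

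**Lemma 2.3.** Let $\gamma$ be a $\{0\}$-weight. Let $w=\prod_{i=1}^M[a_i,b_i]$, where $a_i,b_i$ are families in $\mathrm{Ham}(\Omega_0)$ and the maps $a_{i,t},b_{i,t}$ are supported in $\{\rho_0\le1,\ t\gamma\ge4i\}$. Then
$$w\lesssim\langle\gamma\, r(z_0)\rangle ,$$
with a constant independent of $\gamma$, $M$ and $w$.

*Proof.* **A nonnegative planar path.** Choose $0<\varepsilon<1$ with $\varepsilon\max\gamma\le1$. There is $\kappa\in\mathrm{Ham}(D(10))$ that maps $D(2)$ into the open upper half-plane and satisfies
$$\rho\circ\kappa\le2\rho+\varepsilon\quad\text{on }D(2).$$
Indeed, take $0=s_0<s_1<\dots<s_J=2$ with gaps at most $\varepsilon/4$. Map the discs $D(s_j)$ to nested discs of the same areas inside the half-discs $\{\operatorname{Im}z>0,\ \rho<2s_j+\varepsilon/2\}$.

Put
$$H=\tfrac12f(\rho),\qquad K_0=\tfrac12f(2\rho+\varepsilon),\qquad K_\pm(z)=K_0(\kappa^{-1}(\pm z)),\qquad K=K_++K_- .$$
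The functions $K_\pm$ have disjoint supports and $f$ is nonincreasing, so $0\le K\le H$. Thus the path $g_u=\phi_K^{-u}\phi_H^u$ has a nonnegative Hamiltonian.

Let $E=\kappa(\overline{D(1)})\subset D(3)$. On $D(3)$ we have $\phi^1_H=-\mathrm{id}$, and on $E\cup(-E)$ we have $\phi_K^1=\mathrm{id}$. Hence, for integers $j\geq 0$,
$$g_j|_E=(-1)^j\,\mathrm{id},\qquad E\cap(-E)=\emptyset. \tag{2}$$

**Cancelling the word.** Write $S=S^{\{0\}}_\gamma$. By adding trivial commutators, assume $4M\ge\max\gamma$. By Lemma 2.1(c) we may conjugate $w$ by a cutoff of $\kappa\times\mathrm{id}$. Then $w=w_1\cdots w_{4M}$, where the letters are the conjugates of $a_1,b_1,a_1^{-1},b_1^{-1},a_2,\dots$, and $w_{j,t}$ is supported in $\{z_0\in E,\ t\gamma\ge j\}$.

Define
$$h_j=S\big(u\mapsto g_{j-1}^{-1}\,g_{j-1+\lambda(u-j+1)}\big),\qquad p_j=h_1\cdots h_j .$$
Each $h_j$ has a nonnegative generator, so $\nu(h_j^{-1})=0$. On $\{t\gamma\ge j\}$ the map $p_{j,t}$ equals $g_j\times\mathrm{id}$.

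By (2), conjugation by $p_j$ leaves $w_j$ unchanged for even $j$, and reflects it by $z_0\mapsto-z_0$ for odd $j$. The reflected $a_i$ commutes with $b_i$, since their supports are disjoint. Therefore
$$h_1w_1h_2w_2\cdots h_{4M}w_{4M}=\Big(\prod_jp_jw_jp_j^{-1}\Big)p_{4M}=p_{4M}.$$
The left side is a product of conjugates of the $h_j$, followed by $w$. Hence $\nu(wp_{4M}^{-1})=0$.

**Computing the cost.** We have $p_{4M}=S(u\mapsto\phi_K^{-\Lambda(u)}\phi_H^{\Lambda(u)})$. The path $\phi_H^{\Lambda(u)-u}$ has the bounded generator $(\Lambda(u)-u)H$, and likewise for $K$. Also, each $\gamma K_\pm(z_0)$ is carried to $\gamma K_0(z_0)$ by an element of $\mathrm{Ham}(\Omega_0)$. Evaluating all planar functions at $z_0$, Lemmas 2.1 and 2.2 give
$$p_{4M}\approx\langle-\gamma K_+\rangle\langle-\gamma K_-\rangle\langle\gamma H\rangle\approx\langle\gamma(H-2K_0)\rangle\approx\langle\gamma r\rangle .$$
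The last step uses $|H-2K_0-r|\le C\varepsilon$. ∎

### 2.4. The gain from many variables

By (T1), $\phi_r^1$ is a product of $\ell$ commutators in $\mathrm{Ham}(D(10))$. The number $\ell$ is an absolute constant.

**Lemma 2.4.** Let $I=\{1,\dots,m\}$. Let $\alpha$ be an $I$-weight supported in $\{\rho_0\le1\}$, and let $\gamma$ be a $\{0\}$-weight with $\gamma\ge4\ell\alpha$. Then, uniformly in $\alpha$ and $\gamma$,
$$\langle\alpha\, r^I\rangle\lesssim\langle\gamma\, r(z_0)\rangle .$$

*Proof.* Write $\phi^1_r=\prod_{i=1}^\ell[A_i,B_i]$. Choose smooth paths $A_i(u),B_i(u)$, $u\in\mathbb R$, equal to the identity near $(-\infty,0]$ and to $A_i,B_i$ near $[1,\infty)$. Put
$$c(u)=\prod_{i=1}^\ell[A_i(u),B_i(u)],\qquad w(u)=c(u-1)\,c(u-2)\cdots .$$
The second product is locally finite.

The path $\phi_r^{-\Lambda(u-1)}w(u)$ is constant on $[0,1]$. On each $[j,j+1]$ with $j\ge1$ it runs through one fixed loop, stationary near its ends. By (T2) this loop is contractible, and repeating one contraction gives a bounded generator. The path $\phi_r^{\Lambda(u-1)-u}$ also has a bounded generator. Hence $S^I_\alpha(w)\approx\langle\alpha r^I\rangle$.

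Since $S^I_\alpha$ is a homomorphism, $S^I_\alpha(w)$ is a finite product of blocks of $\ell$ commutators. The entries of the $j$-th block are supported in
$$\{t\alpha\ge j\}\subset\{\rho_0\le1,\ t\gamma\ge4\ell j\}.$$
So Lemma 2.3 applies. ∎

To compare the two sides of Lemma 2.4 we need the same cutoff function on both. The last two coordinates provide this, by the mechanism behind Chekanov's isotopies of product tori [Ch]. Put $\delta=\rho_{m+1}-\rho_{m+2}$.

**Lemma 2.5.** There is an absolute constant $d>0$ with the following property. Some $\Gamma\in\mathrm{Ham}(\Omega_0)$ replaces $\rho_0$ by $\rho_0-\delta$, and preserves all other actions, on the set
$$D(11)^{n-1}\cap\{\rho_0\ge\tfrac14,\ \rho_{m+1}+\rho_{m+2}\le3d\}.$$

*Proof.* Let $\theta=\arg z_0/2\pi$ and $v=(z_{m+1},z_{m+2})$. Choose a homotopy $U_s(\theta)$ of loops in $SU(2)$ from the constant identity loop to $\operatorname{diag}(e^{2\pi i\theta},e^{-2\pi i\theta})$. Let $A_s(\theta,v)$ be the quadratic form in $v$ generating $s\mapsto U_s(\theta)$.

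Regard $A_s$ as a Hamiltonian in $(z_0,v)$ for $z_0\ne0$. Its flow fixes $\theta$, sends $v$ to $U_s(\theta)v$, and changes $\rho_0$ by $O(|v|^2)$. Choose $d$ so that this change is less than $1/8$ when $\pi|v|^2\le3d$.

At $s=1$ the two angles of $v$ have changed by $\theta$ and $-\theta$. Since $\omega$ is preserved, the new action $\rho_0'$ satisfies $d(\rho_0'-\rho_0+\delta)\wedge d\theta=0$. Thus $\rho_0'-\rho_0+\delta$ depends only on $\theta$. It vanishes at $v=0$, so it is zero. Now cut off the Hamiltonian. ∎

Define the absolute constants
$$j_0=\lceil11/d\rceil,\qquad L=4\ell\,2^{j_0},\qquad n_0=L+5 .$$
**From now on $n\ge n_0$**, so that $m>L$.

Fix smooth functions $\chi$ and $\xi$ with values in $[0,1]$, as follows. The function $\chi$ equals $1$ on $[0,10]$ and is supported in $[0,11)$. The function $\xi(\rho_{m+1},\rho_{m+2})$ is supported in $\{\delta>d,\ \rho_{m+1}+\rho_{m+2}<3d\}$ and equals $1$ on a nonempty open set. Put
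$$\Xi=\xi\prod_{i=0}^m\chi(\rho_i).$$

**Proposition 2.6.** We have $\nu(\langle N\,\Xi\,r(z_0)\rangle)\le C$ for all real $N\ge0$.

*Proof.* Let $\vartheta(\rho_0)\in[0,1]$ vanish for $\rho_0\le1/4$ and equal $1$ for $\rho_0\ge1/2$. Define
$$\beta_0=\Xi,\qquad\beta_{j+1}=(1-\vartheta)\beta_j+(\vartheta\beta_j)\circ\Gamma^{-1}.$$
By induction,
$$\beta_j=b_j(\rho_0,\delta)\,\xi\prod_{i=1}^m\chi(\rho_i)\qquad\text{with }0\le b_j\le2^j,$$
and $\beta_j$ is supported in $\{\rho_0\le\max(\frac12,11-jd)\}$. So $\beta=\beta_{j_0}$ is an $I$-weight for $I=\{1,\dots,m\}$. It is supported in $\{\rho_0\le1\}$ and satisfies $\beta\le2^{j_0}\Xi$.

We have $\langle N\beta_jr^I\rangle=\langle N(1-\vartheta)\beta_jr^I\rangle\langle N\vartheta\beta_jr^I\rangle$. Conjugating the second factor by $\Gamma$ gives $\langle N\beta_{j+1}r^I\rangle$. Also, the unitary map exchanging $z_0$ and $z_i$ preserves $\Xi$ and can be cut off in the ball $\Omega_0$. Lemmas 2.1(c) and 2.4 therefore give
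$$\langle mN\,\Xi\,r(z_0)\rangle\approx\langle N\,\Xi\,r^I\rangle\approx\langle N\beta\,r^I\rangle\lesssim\langle LN\,\Xi\,r(z_0)\rangle ,$$
with constants independent of $N$. This says that $\nu(\langle(m-L)N\,\Xi\,r(z_0)\rangle)\le C$. Since $m>L$, the proposition follows. ∎

Fix an open cube $Q\subset\{\rho_0<1,\ \Xi=1\}$, and put $\mu(t)=\lambda(2t-1)$.

**Proposition 2.7.** Let $F\in C^\infty_c(Q)$ satisfy $F\ge0$ and $\int F\le2$. Then the family $(\phi_F^{\mu(t)})_t$ has a generator bounded above by $C$.

*Proof.* Subtract from $F$ a bounded multiple of a fixed bump function, so that the integral becomes zero. The result is a divergence $\sum_j\partial_jF_j$ with $F_j\in C_c^\infty(Q)$. Replacing derivatives by difference quotients gives a function
$$F'=\sum_j(G_j\circ\tau_j^{-1}-G_j)\qquad\text{with }|F-F'|\le C .$$
Here $G_j\in C_c^\infty(Q)$, and $\tau_j\in\mathrm{Ham}(Q)$ is a short translation on the support of $G_j$.

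In the next estimates, $O(\cdot)$ may depend on $F$. The path $c_u=\prod_j[\tau_j,\phi^u_{G_j}]$ has Hamiltonian $K_u=F'+O(u)$ in $C^1$. Hence $F'\circ c_u^{-1}=F'+O(u^2)$. The path $t\mapsto(c_{t/J})^J$ thus has Hamiltonian
$$\frac1J\sum_{i=0}^{J-1}K_{t/J}\circ c_{t/J}^{-i}=F'+O(1/J).$$
Take $J$ large and put $w_t=(c_{\mu(t)/J})^J$. Lemma 2.1(b) gives $(\phi_F^{\mu(t)})_t\lesssim w$.

Replace each $\tau_j$ by a family in $\mathrm{Ham}(Q)$ that equals the identity for $t\le1/4$ and $\tau_j$ for $t\ge1/2$. This does not change $w$, because $\mu=0$ on $[0,1/2]$. Now $w$ is a product of some number $M$ of commutators of families supported in $Q$ and trivial for $t\le1/4$. Lemma 2.3 with $\gamma=16M\,\Xi$, followed by Proposition 2.6, gives $\nu(w)\le C$. ∎

## 3. Squeezing

Write $\mathbb R^{2n}=W\times\mathbb R^2$, with points $(z,q,p)$ and form $\omega_W+dq\wedge dp$. Call $F\in C_c^\infty(Q)$ *admissible* if $F\ge0$ and $\int F\le1$. Put
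$$Y_F=\{(z,q,p)\in Q\times(0,1)\times\mathbb R:\ p<F(z)+1\}.$$

**Lemma 3.1.** There is $C_1=C_1(n)$ with the following property. For every admissible $F$, some symplectomorphism $\Phi$ of $\Omega\times(-1,2)\times\mathbb R$ is the identity on $\{p\le0\}$ and maps $Y_F$ into $\{p<C_1\}$.

*Proof.* Let $H_{t,s}\le C$ be a generator of $(\phi_{2F}^{\mu(t)})_t$. Choose $\zeta:\mathbb R\to[0,1]$ rising from $0$ to $1$, with $\zeta'$ supported in $(-1,2)$, $0\le\zeta'\le1$, and $\zeta'=1/2$ on $[0,1]$. Using $q$ as time, consider the Hamiltonians
$$A_t(q,z)=2\mu(t)\zeta'(q)F(z)\ge0,\qquad B_t(q,z)=\zeta'(q)H_{t,\zeta(q)}(z)\le C.$$
Their flows, started at $q=-1$, agree for $q$ near $2$.

For any such Hamiltonian $G$, the map
$$\Psi_G(z,q,p)=\big(\phi_G^qz,\ q,\ p+G(q,\phi_G^qz)\big)$$
is symplectic and satisfies $(p-G)\circ\Psi_G=p$. Put $E_t=\Psi_{A_t}\Psi_{B_t}^{-1}$. Then $E_0=\mathrm{id}$, because $H_{0,s}=0$. The isotopy $E_t$ preserves $q$, and is stationary for $(z,q)$ outside a compact subset of $\Omega\times(-1,2)$. So it is generated by a compactly supported function of $(z,q)$.

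Since $(p-A_t)\circ E_t=p-B_t$, we have
$$E_t(\{p\ge C+1\})\subset\{p\ge A_t+1\}\subset\{p\ge1\}.$$
Multiply the Hamiltonian of $E_t$ by $\lambda(p)$. The resulting isotopy $E'_t$ is the identity on $\{p\le0\}$ and equals $E_t$ on $\{p\ge C+1\}$. As $A_1=F$ for $q\in[0,1]$, the set $E_1'(\{p\ge C+1\})$ misses $Y_F$. Take $\Phi=(E_1')^{-1}$. ∎

The next lemma moves a general set into such a subgraph.

**Lemma 3.2.** Let $T>1$, $R=(0,1)\times(0,T)$ and $P=Q\times R$. Let $X\subset P$ be compact, with connected complement and $\operatorname{vol}_{2n}X<\operatorname{vol}_{2n-2}Q$. Then $g(X)\subset Y_F$ for some $g\in\mathrm{Ham}(P)$ and some admissible $F$.

*Proof.* Choose $A>T-1$ with $A\operatorname{vol}Q<\operatorname{vol}(P\setminus X)$.

**Step 1: cells and ports.** Divide $\overline Q$ into equal closed cubes $Q_a$, and $\overline R$ into a grid of closed rectangles $R_b$. Call a cell $Q_a\times R_b$ *good* if it is joined to $\partial P$ by a chain of cells, all disjoint from $X$, in which consecutive cells share a facet.

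The set $\overline P\setminus X$ is exhausted by compact connected sets containing $\partial P$. So, for a fine enough grid, all cells meeting $\partial P$ are good, and the good cells have total volume greater than $A\operatorname{vol}Q$.

In the interior of each $R_b$ choose disjoint closed rectangles, called *ports*: one for each pair consisting of a real coordinate direction $e$ of $W$ and a parity. Take them so small that the good volume still exceeds $A\operatorname{vol}Q$ after removing everything lying over a port.

**Step 2: a surface.** Refine the grid on $Q$ to cubes $v+c$, where $c$ is the open cube of small side $\eta$ centred at $0$. For each centre $v$ take a *sheet* $\{v\}\times(0,1)\times(0,T]$.

Suppose that $(v+c)\times R_b$ and $(v+\eta e+c)\times R_b$ both lie in good cells. Let $\Pi=[q_0,q_1]\times[p_0,p_1]$ be the port of $R_b$ labelled by $e$ and by the parity of the index of $v$ in direction $e$. Delete $\Pi$ from both sheets. Add the band $[q_0,q_1]\times J$, where $J$ is the open middle third of $[p_0,p_1]$. Glue it to sheet $v$ along $q=q_0$ and to sheet $v+\eta e$ along $q=q_1$.

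Do this for all such triples $(v,e,b)$. Because of the parity label, each port of each sheet is used at most once. We obtain a surface $\Sigma$ with area form $dq\wedge dp$, whose boundary consists of the top edges of the sheets.

Define $\iota:c\times\Sigma\to\overline P$ on sheet $v$ by $(\zeta,q,p)\mapsto(v+\zeta,q,p)$. On a band use the lifting map of Lalonde and McDuff [LM]:
$$(\zeta,q,p)\mapsto\big(v+\zeta+\eta s(q)e,\ q,\ p-\eta s'(q)\,\omega_W(e,\zeta)\big),\qquad s(q)=\lambda\Big(\frac{q-q_0}{q_1-q_0}\Big).$$
This map is symplectic and injective. For small $\eta$, its image lies over $\Pi$ and over the interior of the union of the two closed cubes concerned. Hence $\iota$ is a symplectic embedding.

Let $\Sigma_0$ be the relative interior in $\Sigma$ of the union of the bands and of the parts of the sheets lying in good cells. By construction $\Sigma_0$ is connected and contains $\partial\Sigma$. Moreover
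$$\iota(c\times\Sigma_0)\cap X=\emptyset,\qquad \eta^{2n-2}\operatorname{area}\Sigma_0>A\operatorname{vol}Q.$$

**Step 3: moving discs in the surface.** The ports have total area less than $T-A$. Hence there is a closed disc $D\subset(0,1)\times(0,T]$ of area $A$ that misses all ports and meets the top edge in one arc. Let $\mathbf D\subset\Sigma$ be the union of its copies in all sheets. Then $\operatorname{area}\mathbf D<\operatorname{area}\Sigma_0$, and $\Sigma\setminus\mathbf D$ is connected.

We claim that a Hamiltonian isotopy, compactly supported in the interior of $\Sigma$, moves $\mathbf D$ into $\Sigma_0$. First retract each disc towards its top arc by a smooth isotopy with such support. Its end map $h$ sends $\mathbf D$ into $\Sigma_0$.

By the area inequality, there is an area form on $\Sigma_0$ that has the original total area, equals $h_*(dq\wedge dp)$ near $h(\mathbf D)$, and is standard off a compact subset of the interior. Moser's method in $\Sigma_0$ therefore lets us assume that $h$ preserves area near $\mathbf D$. Moser's method in $\Sigma\setminus\mathbf D$ then makes $h$ preserve area everywhere. A parametric application makes the whole isotopy area-preserving.

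Each moving disc is simply connected and meets $\partial\Sigma$ in one arc. So near these discs the isotopy has a Hamiltonian vanishing near $\partial\Sigma$. Cutting it off proves the claim.

**Step 4: conclusion.** Multiply this Hamiltonian by a function compactly supported in $c$ and equal to $1$ near a closed cube $c'\subset c$. Transport the product by $\iota$. We get $g_1\in\mathrm{Ham}(P)$ such that $g_1^{-1}(X)$ misses every $(v+c')\times D$.

The part of $g_1^{-1}(X)$ over $\bigcup_v(v+c')$ thus projects to a compact subset of $R\setminus D$, which is an open disc of area $T-A<1$. An element of $\mathrm{Ham}(R)$, cut off in $z$, moves this part into $\{p<1\}$.

The portion of the resulting set in $\{p\ge1\}$ projects to a compact set $Z\subset Q\setminus\bigcup_v(v+c')$. If $c'$ is large enough, then $\operatorname{vol}Z<1/T$. Choose an admissible $F$ equal to $T$ on $Z$. ∎

Fix the box $P_1=\Omega\times(-1,2)\times(-1,C_1)$.

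**Proposition 3.3.** For $X$ as in Lemma 3.2, some element of $\mathrm{Ham}\big(\Omega\times(-1,2)\times(-T,T+C_1)\big)$ maps $X$ into $P_1$.

*Proof.* By Lemma 3.2 we may assume $X\subset Y_F\cap\{0<p<T\}$. Downward translation maps $Y_F$ into itself. So some $\tau\in\mathrm{Ham}(Y_F\cap\{|p|<T\})$ acts on $X$ by $p\mapsto p-T$. The map $\Phi$ of Lemma 3.1 fixes $\tau(X)$ pointwise. Hence $(\Phi\tau^{-1}\Phi^{-1})\tau$ maps $X$ to $\Phi(X)\subset P_1$. Both factors lie in the stated group. ∎

*Proof of Theorem C.* Dilate $X$ by a small factor depending only on $n$. Its volume is then less than $\operatorname{vol}Q$. By (T3) and (T4), an element of $\mathrm{Ham}(\mathbb R^{2n})$ moves it into $Q\times(0,1)\times(0,T)$ for some $T>1$. Apply Proposition 3.3 and dilate back. ∎

## 4. Reducing supports

### 4.1. Corrections near a set of high codimension

**Lemma 4.1.** For every box $P$ there is a box $P^+$ with the following property. Let $S\subset P$ be finite, let $w\in\mathrm{Ham}(P\setminus S)$, and let $\Delta$ be a finite union of affine subspaces of dimension $k\le2n-4$. Then there are a neighbourhood $V$ of $S$ and a compact set $Z\subset W$ of Hausdorff dimension at most $k+1$ such that, for every neighbourhood $O$ of $Z$, some $w'\in\mathrm{Ham}(P)$

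- equals $w$ near $\Delta$,
- is supported in $(O\times\mathbb R^2)\setminus V$, and
- is a product of two commutators in $\mathrm{Ham}(P^+)$.

*Proof.* After a dilation and a translation, assume $\overline P\subset Q\times(0,1)\times(-1,0)$. We show that $P^+=P_1$ works.

Composing $w$ with a map supported in a ball in $P\setminus(S\cup\Delta)$, we may assume its Calabi invariant is zero. By (T1), $w=\prod_{i=1}^M[a_i,b_i]$ with $a_i,b_i\in\mathrm{Ham}(P\setminus S)$. Choose Hamiltonians for these maps. They all vanish on some neighbourhood $V$ of $S$.

Let $\Delta_1$ be the union of $\Delta\cap\overline P$ and its images under all terminal subwords of this word. Let $Z$ be the projection to $W$ of the traces of $\Delta_1$ under the chosen isotopies. Its dimension is at most $k+1<2n-2$, so it has measure zero. Shrinking $O$, we may therefore assume that
$$O\times(0,1)\times(-1,M)\subset Y_F$$
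for some admissible $F$.

Multiply the chosen Hamiltonians by a function of $z$ that is compactly supported in $O$ and equals $1$ near $Z$. The resulting maps $a_i',b_i'$ agree with $a_i,b_i$ near $\Delta_1$. Put $c_i=[a_i',b_i']$ and $w'=c_1\cdots c_M$. Then $w'=w$ near $\Delta$.

We now use a commutator trick from [BIP]. Let $\tau\in\mathrm{Ham}(O\times(0,1)\times(-1,M))$ be a cutoff of the translation $p\mapsto p+1$, chosen so that $\tau^i$ is translation by $i$ on the supports of all $a_j',b_j'$ for $0\le i\le M$. Write $g^{(i)}=\tau^ig\tau^{-i}$. Below, factors with different superscripts have disjoint supports. Put
$$u=\prod_{i=0}^{M-1}(c_{i+1}\cdots c_M)^{(i)}.$$
Then $[u,\tau]=w'\prod_{i=1}^M(c_i^{-1})^{(i)}$, and so
$$w'=[u,\tau]\cdot\Big[\prod_i(a_i')^{(i)},\ \prod_i(b_i')^{(i)}\Big].$$
Conjugate this identity by the map $\Phi$ of Lemma 3.1. The left side is unchanged, and all entries on the right move into $\mathrm{Ham}(P_1)$. ∎

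### 4.2. Making the support narrow

Put $P_0=(-1,1)^{2n}$, with coordinates $(x,y)\in\mathbb R^n\times\mathbb R^n$. The failure of non-squeezing after removal of a thin set is studied in [SSVZ]. We need a version with uniformly bounded supports.

**Lemma 4.2.** For every $a>0$ there are a box $U$ and a finite union $\Delta$ of affine subspaces of dimension $n+1$ with the following property. Every compact $X\subset P_0\setminus\Delta$ is mapped into $D(a)\times\mathbb R^{2n-2}$ by an element of $\mathrm{Ham}(U)$.

*Proof.* Write $x=(x_1,x')$. Let $1/\eta$ be a large integer, and put
$$\Delta=\{x'\in\eta\mathbb Z^{n-1}\cap[-1,1]^{n-1}\}.$$

We first enlarge the holes. In the $x'$-balls of radius $\eta/3$ about the lattice points, choose a compactly supported outward radial diffeomorphism with radial derivative at least $1/2$. We can choose it to push the projection of $X$ to distance at least $\eta/8$ from the lattice. The linear interpolation from the identity consists of maps whose inverses are $2$-Lipschitz. Its cotangent lift therefore keeps $X$ in a fixed bounded set, where we cut it off. It ends with $X$ inside
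$$X_1=\{x\in[-2,2]^n,\ |y|\le2\sqrt n,\ \operatorname{dist}(x',\eta\mathbb Z^{n-1})\ge\eta/8\}.$$

It remains to squeeze the fixed set $X_1$. Put
$$u(x)=\eta x_1+\eta\sum_{j\ge2}\cos(\pi x_j/\eta),\qquad v=\nabla u/|\nabla u|^2 .$$
The field $v$ is bounded, and $\{u=0\}$ is a graph over $\mathbb R^{n-1}$. So the flow of $v$ gives global coordinates on $\mathbb R^n$, with first coordinate $u$ and first coordinate field $v$.

In the associated cotangent coordinates, the first conjugate pair is $(u(x),\langle y,v(x)\rangle)$. On $X_1$ we have $|u|\le(n+1)\eta$ and $|\nabla u|\ge1/2$, hence $|\langle y,v\rangle|\le4\sqrt n$. For small $\eta$ this rectangle has area less than $a$. Map it into $D(a)$, and apply (T4) on a ball containing $X_1$. ∎

### 4.3. Making the volume of the support small

A *$J$-slab* of a box is one of the $J$ equal boxes obtained by cutting it perpendicularly to the $x_1$-axis, or to the $x_2$-axis. The next lemma is in the spirit of Katok's approximation by permutations of cubes [Kat].

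**Lemma 4.3.** Let $P$ be a box, $w\in\mathrm{Ham}(P)$, $J\ge1$ and $\varepsilon>0$. There are $b,\sigma\in\mathrm{Ham}(P)$ such that

- $|b|<\varepsilon$,
- $\sigma$ is a product of $3J$ symplectomorphisms, each supported in a $J$-slab, and
- $\sigma^{-1}wb$ is the identity on an open subset of $P$ of volume greater than $\operatorname{vol}P-\varepsilon$.

*Proof.* In this proof, "most" of a set means an open subset whose complement has volume as small as we please.

Call $A\in Sp(2n,\mathbb R)$ *attainable* if every bounded open $V$ admits arbitrarily $C^0$-small $b\in\mathrm{Ham}(V)$ with $Db=A$ on most of $V$. Symplectic maps preserve volume, so the attainable matrices form a normal subgroup. Unitary matrices are attainable: fill most of $V$ by tiny disjoint balls, and cut off a quadratic Hamiltonian near the boundary of each. Hence every $A$ is attainable.

Fill most of $P$ by tiny disjoint balls. On such a ball, of radius $s$, let $w_0$ be the affine approximation of $w$ at the centre. The Alexander isotopy from the identity to $w^{-1}w_0$ moves points of the ball by $O(s^2)$. Cutting it off inside the ball gives a $C^0$-small $b$ for which $wb$ is locally affine on most of $P$.

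By attainability, we can modify $b$ so that $wb$ is a translation on each of finitely many balls filling most of $P$. Compose with short cutoff translations to make each component of these translation vectors a rational multiple of the corresponding side of $P$.

Divide each side of $P$ into $M$ equal parts, where $M$ is a large multiple of $J$ and of all the denominators. Then $wb$ translates all but a small fraction of the grid boxes onto grid boxes. Extend this partial injection to a permutation of all the grid boxes.

By König's edge-colouring theorem, a permutation of a finite product $I_1\times I_2$ is a product of three permutations, each preserving one of the two coordinates. Let $I_1$ be the $x_1$-index and $I_2$ the set of all other indices. Each of the three permutations then preserves the $x_1$-index or the $x_2$-index. So each is a product of $J$ permutations taking place in single $J$-slabs.

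Within a slab, a permutation is a product of transpositions of adjacent grid boxes. Such a transposition is realized, by translations on slightly shrunken boxes, by a planar area-preserving map cut off in the other variables. Let $\sigma$ be the resulting product. ∎

To apply Proposition 3.3 we must connect the region where the map is the identity to the outside of $P$.

**Lemma 4.4.** Let $w\in\mathrm{Ham}(P)$ be the identity on an open subset of the box $P$ of volume greater than $\operatorname{vol}P-v_0$, and let $\varepsilon>0$. Then there are $b\in\mathrm{Ham}(P)$ with $|b|<\varepsilon$, and a product $w'$ of two commutators in $\mathrm{Ham}(P^+)$, with the following property. The map $(w')^{-1}wb$ is supported in a compact set $X\subset P$ with connected complement and $\operatorname{vol}X<v_0$.

*Proof.* Choose finitely many disjoint balls $B_j\subset P$ of diameter less than $\varepsilon$ on which $w=\mathrm{id}$, together with smaller concentric balls $B_j'$ of total volume greater than $\operatorname{vol}P-v_0$. Let $S$ be the set of centres. Let $\chi_j\in C_c^\infty(B_j)$ equal $1$ on $B_j'$.

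We first find $b\in\mathrm{Ham}(\bigcup B_j)$, equal to the identity on each $B_j'$, with $wb\in\mathrm{Ham}(P\setminus S)$.

Taking $1$-jets at $S$ fibres $\mathrm{Ham}(P)$ over $\mathrm{Conf}_S(P)\times Sp(2n,\mathbb R)^S$, where $\mathrm{Conf}_S(P)$ is the ordered configuration space. The base has fundamental group $\mathbb Z^S$, and an isotopy from the identity to $w$ projects to a loop in it. The $j$-th generator is realized by a full rotation of one complex coordinate about the centre of $B_j$, cut off by $\chi_j$. So, for a suitable product $b_1$ of such twists and their inverses, $wb_1$ is the end of an isotopy $w_t$ with trivial $1$-jets at $S$.

Near each centre, $w_t$ has a generating function that vanishes to third order and is zero for $t=0,1$. Cutting these functions off at a small scale gives a Hamiltonian loop $e_t$ that equals $w_t$ near $S$. The Hamiltonian of $e_t^{-1}w_t$ is then a constant $h_j(t)$ near the $j$-th centre. Compose with the flow of $-\sum_jh_j(t)\chi_j$, whose time-one map we call $b_2$. The resulting Hamiltonian vanishes near $S$, so $b=b_1b_2$ works.

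Apply Lemma 4.1 to $wb$, with $\Delta$ a union of lines, one through each centre. Let $V_j\subset V\cap B_j'$ be a ball about the $j$-th centre. The closed set $Z\times\mathbb R^2$ has dimension at most $4$, so $B_j'\setminus(Z\times\mathbb R^2)$ is connected and has full measure in $B_j'$. In it choose a compact connected set $E_j$ meeting $V_j$, such that $\sum_j\operatorname{vol}E_j>\operatorname{vol}P-v_0$. Take $O$ so small that $O\times\mathbb R^2$ misses all the $E_j$.

Then $(w')^{-1}wb$ is the identity near the connected set
$$(\mathbb R^{2n}\setminus P)\cup\Delta\cup\bigcup_j(V_j\cup E_j).$$
This set lies in one component of the complement of the support. Let $X$ be the complement of that component. ∎

### 4.4. Homeomorphisms close to the identity

The following lemma replaces $C^0$-fragmentation. Call a subset $\Theta$ of an orthant *down-closed* if decreasing coordinates, within the orthant, keeps a point in $\Theta$.

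**Lemma 4.5.** Let $\Theta\subset(0,\infty)^n$ be open and down-closed, and put $U=\{x\in\Theta,\ y\in(0,1)^n\}$. For every compact $K\subset U$ and every $a>0$ there are $\varepsilon>0$ and $M$ with the following property.

Let $\psi$ be a homeomorphism with $|\psi|<\varepsilon$ that is a uniform limit of symplectomorphisms supported in $K$. Then $\psi$ is a product of $M$ commutators, each of an element of $\mathrm{Ham}(U)$ with an element of $\mathrm{Sympeo}(U)$, and one element of $\mathrm{Sympeo}((0,a)^n\times(0,1)^n)$.

*Proof.* Enlarge $K$ to a compact set $(\Theta'\cap[c,\infty)^n)\times[c,1-c]^n\subset U$, with $\Theta'$ down-closed and $0<c<a/2$. Fix $0<\eta<c/5$, and put $K_b=K\cap\{x_1\le b\}$.

Suppose that $\psi$ is supported in $K_b$, with $b\ge c+5\eta$ and $|\psi|<\eta/2$. Let $\tau$ be the translation $x_1\mapsto x_1-2\eta$. Choose a smooth function $s$ with $s'\ge1$ such that $s(x)=x-2\eta$ for $x\le b-2\eta$ and $s(x)=x$ for $x\ge b-\eta$. Let $\sigma$ be the symplectomorphism
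$$(x_1,y_1)\mapsto\Big(s(x_1),\ \tfrac12+\frac{y_1-\frac12}{s'(x_1)}\Big).$$

Both $\tau$ and $\sigma$ are ends of Hamiltonian isotopies that decrease $x_1$ by an amount in $[0,2\eta]$ and do not increase $|y_1-\frac12|$. These isotopies keep $K$ inside $U$. So $\tau$ and $\sigma$ agree near $K$ with elements of $\mathrm{Ham}(U)$, and
$$\varphi=(\tau\psi\tau^{-1})(\sigma\psi^{-1}\sigma^{-1})=[\tau\psi\tau^{-1},\sigma\tau^{-1}]$$
is a commutator of the required kind.

Since $\sigma=\tau$ on $\{x_1\le b-2\eta\}$, the map $\varphi$ is the identity on $\{x_1<b-5\eta\}$. It is also supported in $\tau(K_b)\cup\sigma(K_b)$. By down-closedness it is supported in $K_b$.

On $\{x_1>b-\eta/2\}$, both $\sigma\psi^{-1}\sigma^{-1}\psi$ and $\tau\psi\tau^{-1}$ are the identity. Hence $\varphi\psi$ is supported in $K_{b-\eta/2}$.

The operation $\psi\mapsto\varphi\psi$ is $C^0$-continuous, fixes the identity, and applies equally to the smooth approximations of $\psi$. If $\varepsilon$ is small enough, we can therefore repeat it a fixed finite number of times in each coordinate $x_j$. At the end the supports lie in $K\cap\{x_j\le c+5\eta\text{ for all }j\}$, and $c+5\eta<a$. ∎

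## 5. Proofs of Theorem A and Corollary B

Call a subset of $\mathrm{Sympeo}(\mathbb R^{2n})$ *negligible* if there is an integer $M$ such that each of its elements is a product of $M$ commutators in $\mathrm{Sympeo}(MP_0)$ and one element of $\mathrm{Sympeo}(\frac12P_0)$.

Negligibility is preserved by finite unions, products and inverses. It is also preserved by taking all conjugates by elements of $\mathrm{Sympeo}(U)$, for a fixed bounded $U$. Three further facts hold for any box $P$.

**(N1)** For large $J$, the group $\mathrm{Sympeo}$ of each $J$-slab of $P$ is negligible. Indeed, by (T3) and (T4), a fixed Hamiltonian diffeomorphism moves the slab into $\frac12P_0$.

**(N2)** For small $\varepsilon$, the set $\{\psi\in\mathrm{Sympeo}(P):|\psi|<\varepsilon\}$ is negligible. Indeed, after an affine symplectic change of coordinates, Lemma 4.5 applies with $K=\overline P$ and $\Theta$ a cube. For small $a$, the box $(0,a)^n\times(0,1)^n$ can be moved into $\frac12P_0$.

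**(N3)** If $\mathrm{Ham}(P)$ is negligible, so is $\mathrm{Sympeo}(P)$. Indeed, $\mathrm{Symp}(P)$ is negligible by (T4). Every element of $\mathrm{Sympeo}(P)$ is the product of an element of $\mathrm{Symp}(P)$ and one covered by (N2).

**Proposition 5.1.** The group $\mathrm{Sympeo}(P_0)$ is negligible.

*Proof.* Fix $s>0$ with $sP_1\subset\frac12P_0$. Apply Lemma 4.2 with $a$ small, followed by (T3) and (T4). This gives a fixed set $\Delta$, a fixed box $U$ and a fixed $T>1$ such that every compact subset of $P_0\setminus\Delta$ is mapped by an element of $\mathrm{Ham}(U)$ into the box
$$P=s\cdot\big(Q\times(0,1)\times(0,T)\big).$$

We first show that $\mathrm{Ham}(P)$ is negligible. Let $w\in\mathrm{Ham}(P)$. Apply Lemmas 4.3 and 4.4, with $J$ as in (N1), with $v_0=s^{2n}\operatorname{vol}Q$, and with $\varepsilon<v_0$ as in (N2). Up to factors from fixed negligible sets, $w$ is then supported in a compact set $X\subset P$ with connected complement and volume less than $v_0$. By Proposition 3.3, dilated by $s$, a Hamiltonian diffeomorphism supported in a fixed box moves $X$ into $sP_1\subset\frac12P_0$. So $\mathrm{Ham}(P)$ is negligible, and by (N3) so is $\mathrm{Sympeo}(P)$.

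Now let $w\in\mathrm{Ham}(P_0)$. Since $n+1\le2n-4$, Lemma 4.1 applies to $\Delta$ with $S=\emptyset$. After multiplication by two commutators in $\mathrm{Ham}(P_0^+)$, the map $w$ is compactly supported in $P_0\setminus\Delta$. It is then conjugate, by an element of $\mathrm{Ham}(U)$, to an element of $\mathrm{Symp}(P)$. Thus $\mathrm{Ham}(P_0)$ is negligible, and (N3) finishes the proof. ∎

### Proof of Theorem A(2)

This step follows Fathi [F]. Let $M$ be given by Proposition 5.1, and let $\psi_0\in\mathrm{Sympeo}(P_0)$. Applying the proposition at successive scales gives $\psi_j\in\mathrm{Sympeo}(2^{-j}P_0)$ such that $\psi_j\psi_{j+1}^{-1}$ is a product of $M$ commutators in $\mathrm{Sympeo}(2^{-j}MP_0)$.

Let $\tilde\psi_j$ be the conjugate of $\psi_j$ by the translation $x_1\mapsto x_1+10M2^{-j}$. The maps $\tilde\psi_j$ have disjoint supports. Put
$$V_j=2^{-j}\big((4M,11M)\times(-M,M)^{2n-1}\big).$$
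Then $\tilde\psi_j\tilde\psi_{j+1}^{-1}$ is a product of $M+1$ commutators in $\mathrm{Sympeo}(V_j)$. The extra commutator comes from a cutoff translation.

The sets $V_j$ with $j$ of a given parity are pairwise disjoint and shrink to $0$. An infinite product of elements of $\mathrm{Sympeo}(V_j)$, one for each such $j$, is therefore a homeomorphism. It lies in $\mathrm{Sympeo}(12MP_0)$, since we may approximate finitely many factors and omit the rest. Hence each bracket in
$$\tilde\psi_0=\Big(\prod_{j\text{ even}}\tilde\psi_j\tilde\psi_{j+1}^{-1}\Big)\Big(\prod_{j\text{ odd}}\tilde\psi_j\tilde\psi_{j+1}^{-1}\Big)$$
is a product of $M+1$ commutators in that group. So $\psi_0$ is a product of $2M+2$ commutators in $\mathrm{Sympeo}(22MP_0)$. Since $B\subset P_0$, this proves (2). ∎

### Proof of Theorem A(1)

We treat every domain $U=\{z\in\mathbb C^n:(\rho_1,\dots,\rho_n)\in\Theta\}$, where $\Theta\subset[0,\infty)^n$ is nonempty, relatively open and down-closed. This covers all the domains in the theorem.

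Let $\mathcal N\ne1$ be a normal subgroup of $\mathrm{Sympeo}(U)$. Some element of $\mathcal N$ displaces a ball $B_0$. By (1), $\mathcal N$ contains all commutators in $\mathrm{Sympeo}(B_0)$. By part (2), it contains $\mathrm{Sympeo}(B_1)$ for a smaller ball $B_1$. Since $\mathrm{Ham}(U)$ is transitive on $U$, every point has a neighbourhood $V$ with $\mathrm{Sympeo}(V)\subset\mathcal N$. By (T1) and (T4), $\mathrm{Symp}(U)\subset\mathcal N$.

Let $U^\circ=\{z\in U:z_j\notin[0,\infty)\text{ for all }j\}$. In action-angle coordinates, $U^\circ$ has the form required by Lemma 4.5. We claim that every compact $K\subset U$ can be moved into $U^\circ$ by an element of $\mathrm{Ham}(U)$.

Suppose that $\rho_j<A$ on $K$ for all $j$. Consider the planar Hamiltonian $-\chi(\rho)h(\theta)$, where $\theta=\arg z/2\pi$. Here $0\le\chi\le1$, with $\chi=0$ near $0$ and $\chi=1$ for $\rho\ge\varepsilon$. The periodic function $h$ satisfies $h(0)=0$, $h'(0)=-A$ and $h'\le\varepsilon$.

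The flow has $\dot\rho=\chi h'\le\varepsilon$ and preserves the ray $\{\theta=0\}$. Its time-one map moves $D(A)$ off $\{\theta=0,\ \rho\ge\varepsilon\}$. Follow it by the translation by $-\sqrt{\varepsilon/\pi}$, which moves the image off $[0,\infty)$. Apply this isotopy in every coordinate. On $K$ each action increases by at most $O(\sqrt\varepsilon)$, so for small $\varepsilon$ the isotopy keeps $K$ in $U$. Cutting it off proves the claim.

Now let $\psi\in\mathrm{Sympeo}(U)$. After conjugation, its smooth approximations are supported in a compact set $K\subset U^\circ$. Choose $a>0$ with $\mathrm{Sympeo}(D(a)^n)\subset\mathcal N$. Multiplying $\psi$ by the inverse of a smooth approximation, which lies in $\mathcal N$, we may assume that Lemma 4.5 applies to it. All the factors given by that lemma lie in $\mathcal N$. Hence $\psi\in\mathcal N$. ∎

### Proof of Corollary B

Part (1) holds because $\mathrm{Hameo}(U)$ is a nontrivial normal subgroup. Infinite twists are uniform limits of smooth twists, so they lie in $\mathrm{Sympeo}(U)$. Part (2) holds because a nonabelian simple group has no nonzero homomorphism to $\mathbb R$.

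For (3), let $B_0\subset\mathbb{CP}^n$ be a Darboux ball displaced by $e\in\mathrm{Ham}(\mathbb{CP}^n)$. Let $\phi\in\mathrm{Ham}(N^{-1}B_0)$ have nonzero Calabi invariant. Entov and Polterovich [EnP] constructed a homogeneous quasimorphism on $\mathrm{Ham}(\mathbb{CP}^n)$ that is Lipschitz for the Hofer norm and equals the Calabi homomorphism on displaceable balls. Thus $\|\phi^j\|_{\mathrm{Ham}}\to\infty$.

On the other hand, each $\phi^j$ is a product of $N$ commutators in $\mathrm{Sympeo}(B_0)=\mathrm{Hameo}(B_0)$. The norm $\|\cdot\|_{\mathrm{Hameo}}$ is the infimum of the Hofer lengths of continuous Hamiltonian paths, and is conjugation invariant [Oh, §4]. So (1) gives
$$\|\phi^j\|_{\mathrm{Hameo}}\le4N\|e\|_{\mathrm{Ham}}\qquad\text{for all }j.$$
Approximating the entries of these commutators by elements of $\mathrm{Ham}(B_0)$ shows in the same way that $\phi^j$ is a $C^0$-limit of Hamiltonian diffeomorphisms of Hofer norm at most $4N\|e\|_{\mathrm{Ham}}$. Lower semicontinuity therefore fails at $\phi^j$ for large $j$. ∎
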